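# Chemotaxis in a viscous fluid: blow-up for every gravity, suppression for every viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the parabolic–elliptic Keller–Segel equation coupled by buoyancy to the Stokes or Navier–Stokes equations. In two dimensions we prove stable finite-time blow-up for every gravity, every viscosity and every mass above $8\pi$. This answers questions of Hu–Kiselev and Kiselev–Sarsam. Conversely, with an absorbing boundary, we show that strong gravity quenches any bounded initial density for the full Navier–Stokes system, at any fixed viscosity, in two and three dimensions. For conserved mass in planar domains, we prove suppression above a viscosity threshold that does not depend on gravity.

## 1. Introduction

Let $d\in\{2,3\}$, $g,\nu>0$ and $\kappa\in\{0,1\}$. We consider

$$
\begin{aligned}
&\partial_t\rho+u\cdot\nabla\rho=\Delta\rho-\operatorname{div}(\rho\nabla c),\\
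&\partial_tu+\kappa\,u\cdot\nabla u-\nu\Delta u+\nabla p=-g\rho\, e_d,\qquad \operatorname{div}u=0 .
\end{aligned}\tag{1.1}
$$

The flow is Stokes for $\kappa=0$ and Navier–Stokes for $\kappa=1$. Reflecting the domain changes the sign of the force. We use four settings.

- **(D)** $\Omega$ is smooth and bounded, $-\Delta c=\rho$, and $\rho=c=0$, $u=0$ on $\partial\Omega$.
- **(N)** $\Omega$ is smooth and bounded, $-\Delta c=\rho-|\Omega|^{-1}\int\rho$, and $\partial_n\rho=\partial_nc=0$, $u=0$ on $\partial\Omega$.
- **(C)** $\Omega=\mathbb T\times(0,\pi)$, with $\rho,c$ as in (N), and $u_2=\partial_2u_1=0$ on $\partial\Omega$.
- **(P)** $\Omega=\mathbb R^2$ and $\nabla c=K*\rho$, where $K(x)=-x/(2\pi|x|^2)$.

### Previous results

For a planar *Darcy* flow, buoyancy of any strength prevents all blow-up. Hu, Kiselev and Yao [HKY] proved this in a channel, and Kiselev and Sarsam [KS] in a large class of domains. For viscous flow, the best results were the following.

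- Hu and Kiselev [HK] proved global regularity and decay for Stokes flow in (D), when $g$ is large depending on the data. They write: "We are unable to prove global regularity for all $g$, and we are not sure if it is true."
- Hu [Hu] proved global regularity for Navier–Stokes flow in (C), when $g/\nu$ is large and $\nu\ge C(g/\nu)^2e^{(g/\nu)^2}$. He presents this as a first step towards suppression at moderate viscosity. Other large-mass results perturb a strong shear flow [ZZZ, LXX].
- Wang, Wei and Zhang [WWZ] proved global regularity in (P) for mass at most $8\pi$. Du, Wang and Zhang [DWZ] treated the fully parabolic no-flux system for mass below $4\pi$. Their sharpness example has no buoyancy.
- Li and Zhou [LZ] constructed blow-up in $\mathbb R^3$.

To my knowledge, no planar blow-up was known for any $g\ne0$. For Hu's system, [KS, §1.3] lists this as open even for very small $g$.

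### New results

**Theorem 1 (blow-up for every gravity).** Let $d=2$, in any of the four settings. Fix $g,\nu>0$, $\kappa\in\{0,1\}$, and $u_0$ in the domain of the Stokes operator. Let $M_0>8\pi$, $x_*\in\Omega$ and $\delta>0$.

There is $0\le\rho_0\in C_c^\infty(\Omega)$ of mass $M_0$ whose solution blows up at a time $T_*\le\delta$. As $t\uparrow T_*$, $\rho(t)$ converges weakly near $x_*$ to a measure with an atom of mass in $[8\pi,8\pi+\delta]$, located within $\delta$ of $x_*$. The same conclusions hold for all nonnegative data close enough to $\rho_0$ in $L^1\cap L^\infty$.

So the Darcy theorem has no viscous analogue, and the threshold $8\pi$ of [WWZ] is sharp for every $g$. The conclusion reverses if the data are fixed first.

**Theorem 2 (suppression for every viscosity).** Let $d\in\{2,3\}$, $\nu>0$ and $\kappa\in\{0,1\}$, in setting (D). Let $\gamma$ be the first Dirichlet eigenvalue of $\Omega$. There is $C=C(\Omega,\nu)$ with the following property. Suppose that $A\ge1$, $u_0\in L^2_\sigma$, and

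$$0\le\rho_0\le A,\qquad \|u_0\|_2^2\le gA,\qquad g\ge\exp(CA^{2+d/2}).$$

Then a global weak solution exists. Every weak solution satisfies $\rho\le 2A$ and

$$\|\rho(t)\|_\infty\le \frac{CA^{2+d/2}}{\log g}\,e^{-\gamma t/2}\qquad\text{for } t\ge \frac1{2A}.$$

If $d=2$ or $\kappa=0$, the solution is smooth for $t>0$.

Weak solutions are defined in §2. For three-dimensional Navier–Stokes flow the velocity is a Leray solution, and we do not claim that it is smooth.

**Theorem 3 (conserved mass).** Let $d=2$ and $\kappa\in\{0,1\}$, in setting (N). For every $A\ge1$ there is $S=S(\Omega,A)$ such that, if

$$0\le\rho_0\le A,\qquad\|u_0\|_2^2\le gA,\qquad \nu\ge S,\qquad g\ge S\nu,$$

then the solution is global and $\sup_t\|\rho(t)\|_2\le C(\Omega,A)$.

Unlike in [Hu], $g$ may tend to infinity with $\nu$ fixed. Suppression with conserved mass at small viscosity remains open.

### Methods

The obstacle to Theorem 1 is that a cluster of radius $r$ sinks at a speed of order $\log(1/r)$. A tight cluster of critical mass could therefore leave the excess mass behind, and the usual virial argument does not close.

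We show instead that, near a point mass $8\pi$, an integrated mass function approximately solves the *planar heat equation*. The core is invisible to this equation, because a point is removable for bounded solutions. This yields an iteration in the style of De Giorgi's improvement of flatness. The linear operator behind it is the outer operator of the fluid-free constructions [HV, RS, CGMN, BDPM], but we need no core profile, spectral theory or symmetry.

Theorem 2 uses the potential energy bound of [HK]; see also [CNR]. The new point is that the Reynolds stress cannot carry the weight of the cells to a cold no-slip wall. We prove this with Hopf's logarithmic cutoff [Ho]. Theorem 3 uses the stratification mechanism of [HKY, Hu, KS].

## 2. Preliminaries

Write $\rho(E)=\int_E\rho$, $B_r=B(0,r)$ and $Y(t)=\|\rho(t)\|_2^2$. Let $\mathcal A$ be the Stokes operator and $\mathbb P$ the Leray projection.

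In two dimensions we use the standard local theory (compare [HK, §2] and [Hu, §3]). For $0\le\rho_0\in L^1\cap L^\infty$ and $u_0\in L^2_\sigma$, there is a unique maximal solution on $[0,T_*)$, smooth for $t>0$. The density is nonnegative and its mass does not increase. If $T_*<\infty$, then $Y$ is unbounded.

In Theorem 2, a *weak solution* on $[0,T]$ is a pair with

$$0\le\rho\in L^\infty_{t,x}\cap L^2_tH_0^1,\qquad u\in C_w([0,T];L^2_\sigma)\cap L^2_tH^1_0 .$$

It solves the initial value problem in distributions and obeys

$$\tfrac12\|u(t)\|_2^2+\nu\int_0^t\|\nabla u\|_2^2\le\tfrac12\|u_0\|_2^2-g\int_0^t\!\!\int\rho u_d. \tag{2.1}$$

Then $\partial_t\rho\in L^2_tH^{-1}$, so the chain rule applies to $\rho$.

In every setting $-\Delta c\le\rho$. Hence, for convex $F$ with $F(0)=F'(0)=0$,

$$\frac d{dt}\int F(\rho)+\int F''(\rho)|\nabla\rho|^2\le\int\big(\rho F'(\rho)-F(\rho)\big)\rho. \tag{2.2}$$

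The velocity does not appear here. In particular,

$$Y'+2\|\nabla\rho\|_2^2\le\int\rho^3. \tag{2.3}$$

Let $k(t)=k_0/(1-k_0t)$, so that $k'=k^2$. Approximating $F=(\rho-k)_+$ in (2.2) gives $\frac d{dt}\int(\rho-k)_+\le k\int(\rho-k)_+$. Therefore

$$\int(\rho(t)-k(t))_+\le\frac1{1-k_0t}\int(\rho_0-k_0)_+\qquad(t<1/k_0). \tag{2.4}$$

As a special case,

$$\rho(s)\le A\quad\Longrightarrow\quad \rho\le2A\ \text{ on }[s,s+1/(2A)]. \tag{2.5}$$

## 3. Three planar estimates

In §§3–5, $d=2$ and the mass is at most $M:=M_0+1$. Fix a small disc $B_*$ centred at $x_*$, with closure in $\Omega$. Constants in this section may depend on $\Omega,B_*,M,g,\nu,u_0$, but not otherwise on $\rho_0$.

Extend $\rho$ by zero to $\mathbb R^2$. In (C), first restrict it to a period centred at $x_*$. Interior regularity of the Green function gives $|\nabla c-K*\rho|\le CM$ on $B_*$. Put $b=u+\nabla c-K*\rho$. For $\varphi\in C_c^\infty(B_*)$, the usual symmetrization gives

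$$\frac d{dt}\int\varphi\rho=\int(\Delta\varphi+b\cdot\nabla\varphi)\rho-\frac1{4\pi}\iint H_\varphi(x,y)\rho(x)\rho(y), \tag{3.1}$$

where

$$H_\varphi(x,y)=\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}.$$

The rescaling $\rho\mapsto R^2\rho(X+Rx,t_0+R^2t)$ preserves mass and (3.1), and multiplies the drift $b$ by $R$.

**Lemma 3.1.** There is $T_0>0$ such that, for $t<\min(T_0,T_*)$,

$$\|b(t)\|_{L^\infty(B_*)}\le C\log\Big(2+\sup_{s\le t}Y(s)\Big).$$

*Proof.* Put $\mathcal S(t)=e^{-\nu t\mathcal A}\mathbb P$. For $1<p<\infty$ and $t\le1$,

$$\|\mathcal S(t)f\|_p+t^{1/2}\|\nabla \mathcal S(t)f\|_p\le C_p\|f\|_p .$$

In bounded domains this follows from [G]. In (P), and in (C) after reflection to a torus, it follows from the heat kernel.

The Gagliardo–Nirenberg inequalities and the semigroup property give $\|\mathcal S(t)\|_{2\to\infty}\le Ct^{-1/2}$. By duality the same bound holds from $L^1$ to $L^2$. Composition and interpolation then give, for $q\in\{8,\infty\}$,

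$$\|\mathcal S(t)f\|_q\le Ct^{-1+1/q}\|f\|_1,\qquad \|\mathcal S(t)\operatorname{div}F\|_q\le Ct^{-3/4+1/q}\|F\|_4 .$$

The second estimate uses the dual of the gradient bound in $L^{4/3}$.

Duhamel's formula yields $\|u(t)\|_8\le C+Ct^{3/8}\sup_{s\le t}\|u(s)\|_8^2$. So $\|u\|_8\le C$ up to a fixed time $T_0$. With $N=\sup_{s\le t}\|\rho(s)\|_2$, a second use of Duhamel's formula gives

$$\|u(t)\|_\infty\le C+C\int_0^t\min\big(Ms^{-1},Ns^{-1/2}\big)\,ds\le C\log(2+N).\qquad\square$$

**Lemma 3.2.** There is $m_0=m_0(\Omega)\in(0,1)$ with the following property. Suppose that at time $t$ every disc of a given radius $r\le1$ has mass at most $m_0$, and that $Y(t)\ge2M/r^2$. Then $Y'(t)\le0$.

*Proof.* Take cutoffs $\theta_j$ supported in discs of radius $r$, with bounded overlap, such that the sets $\{\theta_j=1\}$ cover $\Omega$. Apply $\|v\|_3^3\le C\|v\|_1\|v\|_{H^1}^2$ to $\theta_j\rho$ and sum. For small $m_0$ this gives

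$$\int\rho^3\le\|\nabla\rho\|_2^2+r^{-2}Y.$$

By (2.3) and $\int\rho^3\ge Y^2/M$, we get $Y'\le-Y^2/M+2Y/r^2$. $\square$

The next lemma is a local version, with drift, of the Gaussian monotonicity argument of Wei [W].

**Lemma 3.3.** Let $B(x_0,r)\subset B_*$, $r\le1/4$ and $a>0$. Suppose that on $[t_0-r^4,t_0]$ this disc has mass at most $8\pi-a$, and that $|b|\le1/r$ in it. Then for $0<s_*\le r^4$,

$$\rho(t_0)\big(B(x_0,\sqrt{s_*})\big)\le C(s_*/r^4)^{a/8\pi}+Cr .$$

*Proof.* Take $x_0=0$. Put

$$s=t_0+s_*-t\le2r^4,\qquad \psi=e^{-|x|^2/4s}.$$

Let $\varphi$ be $\psi$ times a standard cutoff equal to $1$ on $B_{r/4}$ and supported in $B_{r/2}$. Where $\varphi\ne\psi$, we have $\psi\le e^{-c/\sqrt s}$. So $\varphi-\psi$ and its derivatives of order at most two are $O(1)$.

The mass outside $B_r$ induces a drift of at most $M/(\pi r)$ on $B_{r/2}$. We absorb it into $b$ and restrict the double integral in (3.1) to $B_r\times B_r$.

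We have $\partial_t\psi+\Delta\psi=-\psi/s$, and

$$-H_\psi=\frac{\psi(x)+\psi(y)}{4s}+\frac{(\psi(x)-\psi(y))(|x|^2-|y|^2)}{4s|x-y|^2}\le\frac{\psi(x)+\psi(y)}{4s}.$$

Hence $w=\int\varphi\rho$ satisfies

$$w'\le-\frac{a}{8\pi s}\,w+\frac C{r\sqrt s}.$$

Integration gives $w(t_0)\le M(s_*/r^4)^{a/8\pi}+Cr$. Finally, $\varphi(\cdot,t_0)\ge e^{-1/4}$ on $B_{\sqrt{s_*}}$. $\square$

## 4. Passing to a smaller scale

For $0\le f\in L^1(\mathbb R^2)$, define the radial function

$$G_f(x)=\int\big(|x|^2-|y|^2\big)_+f(y)\,dy-8\pi|x|^2 .$$

As a function of $\sigma=|x|^2$, it is convex, vanishes at $0$, and has derivative $f(B_{\sqrt\sigma})-8\pi$.

If $f$ is a small bump at the origin with mass $8\pi+\varepsilon$ and second moment $\varepsilon$, then $G_f=\varepsilon(|x|^2-1)$ outside the bump. We show that this shape reappears at a smaller scale.

Fix a smooth radial $\chi$ with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$. The absolute constant $\eta\in(0,1/10)$ is chosen in Step 1 below.

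**Definition.** The function $f$ is *$\varepsilon$-good* if:

- **(G1)** $|G_f(x)/\varepsilon-(|x|^2-1)|\le\eta$ for $\eta\le|x|^2\le1/\eta$;
- **(G2)** $f(B_\ell)\le8\pi+2\varepsilon\ell$ for all $\ell\ge1$;
- **(G3)** $|\int x\chi f|\le\varepsilon^{3/4}$.

An $\varepsilon$-good function satisfies

$$f(B_1)\ge8\pi+\frac\varepsilon2,\qquad\int_{B_1}|y|^2f\le3\varepsilon,\qquad|G_f(x)|\le3\varepsilon(1+|x|^3). \tag{4.1}$$

For the first bound, compare the slope at $\sigma=1$ with the chord over $[1/2,1]$. The integral in the second equals $f(B_1)-8\pi-G_f|_{\sigma=1}$. The third follows from convexity, because the slope is at most $2\varepsilon$ for $\sigma\le1$ and lies in $[0,2\varepsilon\sqrt\sigma]$ for $\sigma\ge1$.

**Proposition 4.1.** There are $\lambda\in(0,2^{-20}]$ and $\varepsilon_*>0$, depending only on $M$, with the following property. Let $f$ be $\varepsilon$-good, with $\varepsilon\le\varepsilon_*$. Then there are $t'\in[1/8,1/2]$ and $\varepsilon'\in[\varepsilon/2,2\varepsilon]$ such that the following holds.

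Let $\rho\ge0$ have mass at most $M$ on $[0,t_1]$, where $t_1\le t'$ and $\rho(0)=f$. Suppose that (3.1) holds for all $\varphi\in C_c^\infty(B_{4/\varepsilon})$, with $|b|\le\varepsilon^2$. Then:

**(a)** For $t\le t_1$, we have $\rho(t)(B_{1/4})\ge8\pi-\sqrt\varepsilon$, and every disc of radius $\varepsilon$ centred in $B_{1/2}$ has mass at most $8\pi-\varepsilon^2$.

**(b)** If $t_1=t'$, then $\lambda^2\rho(\xi+\lambda\,\cdot\,,t')$ is $\varepsilon'$-good for some $|\xi|\le1$.

*Proof.* We choose $\eta$, then $\lambda$, then $\varepsilon_*$. Constants depend only on $M$ unless a subscript shows otherwise.

**Step 1: the comparison solution.** Put $U=e^{t\Delta}(G_f/\varepsilon)$ on $\mathbb R^2$. By (G1) and (4.1), the difference $U-(|x|^2+4t-1)$ tends to zero as $\eta\to0$, uniformly in $f$ and $\varepsilon$. The convergence holds in every $C^k(B_1\times[1/8,1/2])$, and uniformly on $\{|x|=1/2\}\times[0,1/8]$. Fix $\eta$ so that:

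- $U\le-1/8$ on $\{|x|=1/2\}\times[0,1/8]$;
- $2\le\partial_tU\le8$ on $B_1\times[1/8,1/2]$;
- $U(0,1/5)<0<U(0,1/2)$.

Let $T\in(1/5,1/2)$ be the zero of $U(0,\cdot)$. Set

$$E=\tfrac14\partial_tU(0,T)\in[\tfrac12,2],\qquad t'=T-\tfrac14\lambda^2,\qquad\varepsilon'=E\varepsilon .$$

Since $U$ is radial and solves the heat equation, Taylor's formula gives

$$U(x,t)=E\big(|x|^2+4(t-T)\big)+O\big(|x|^4+|t-T|^2\big).$$

Thus, for $|x|\le1/\lambda$,

$$\left|\frac{U(\lambda x,t')}{E\lambda^2}-(|x|^2-1)\right|\le C\lambda^2(1+|x|^4). \tag{4.2}$$

For small $\lambda$, (4.2) and the first two properties above imply:

$$\text{for each }t\le t',\quad U(\cdot,t)\le-\lambda^2/4\ \text{ on }\{|x|=\lambda/2\}\text{ or on }\{|x|=1/2\}. \tag{4.3}$$

**Step 2: bounds of order $\varepsilon$.** For $\ell=1,2,4,\dots$, put

$$m_\ell=\int\chi(x/\ell)\rho-8\pi,\qquad J=\int|x|^2\chi(x/2)\rho,\qquad Z=\varepsilon+J+\sup_\ell\frac{|m_\ell|}\ell .$$

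Then $Z\le C$ at all times, and $Z(0)\le C\varepsilon$ by (G2) and (4.1).

Let $A_\ell=B_{2\ell}\setminus B_\ell$. We have $\rho(A_1)\le J$, and $\rho(A_\ell)\le m_{2\ell}-m_{\ell/2}$ for $\ell\ge2$. Hence $\rho(A_\ell)\le3\ell Z$ and $|\rho(B_1)-8\pi|\le Z$. Also,

$$W:=\int_{|y|\ge1}\frac{\rho(y)}{|y|}\,dy\le\sum_\ell\min(3Z,M/\ell)\le CZ^{3/4}.$$

For $\varphi=\chi(\cdot/\ell)$, the kernel $H_\varphi$ is bounded and vanishes unless one point lies in $A_\ell$. So $|m_\ell'|\le C\ell Z$ for $\ell\le1/\varepsilon$. For larger $\ell$, the bound $|m_\ell|/\ell\le C\varepsilon$ is trivial.

To estimate $J'$, put $m=\rho(B_1)$ and split (3.1) as follows.

- The sets $B_1$ and $B_1\times B_1$ contribute $4m(1-m/8\pi)=O(Z)$.
- Terms with a point in $B_8\setminus B_1$ contribute $O(Z)$.
- Pairs with $|x|<1$ and $|y|\ge8$ have $|H_\varphi|\le C|x|/|y|$. They contribute $O(J^{1/2}W)=O(Z)$.
- The drift contributes $O(\varepsilon^2)$, and all other terms vanish.

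Thus $Z(t)\le C\varepsilon+C\int_0^tZ$, and so $Z\le C\varepsilon$ on $[0,t_1]$. Consequently, for some $C_1\ge1$ independent of $\lambda$,

$$\rho(B_\ell)\le8\pi+C_1\varepsilon(1+\ell)\quad(\ell>0),\qquad |G_{\rho(t)}(x)|\le C\varepsilon(1+|x|^3). \tag{4.4}$$

For $|x|\le1$, the last bound uses the identity $G_\rho=\sigma(m-8\pi)-\int_{B_1}\min(\sigma,|y|^2)\rho$.

For each fixed $r>0$, Chebyshev's inequality and Cauchy–Schwarz also give

$$|\rho(B_r)-8\pi|\le C_r\varepsilon,\qquad\int_{B_r}|y|\rho\le C_r\varepsilon^{1/2},\qquad\int_{|y|\ge r}\frac{\rho}{1+|y|}\le C_r\varepsilon^{3/4}. \tag{4.5}$$

Every smooth compactly supported $\varphi$ satisfies

$$|H_\varphi(x,y)|\le\frac{C_\varphi}{(1+|x|)(1+|y|)}. \tag{4.6}$$

For $\varphi=x_i\chi$, we have $\Delta\varphi=0$ on $B_1$ and $H_\varphi=0$ on $B_1\times B_1$. So (3.1), (4.5), (4.6) and (G3) give

$$\Big|\int x\chi\,\rho(t)\Big|\le C\varepsilon^{3/4}. \tag{4.7}$$

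**Step 3: the heat equation.** We claim that for $\zeta\in C_c^\infty(\mathbb R^2\setminus\{0\})$ and small $\varepsilon$,

$$\frac d{dt}\int\zeta\,G_\rho=\int\Delta\zeta\,G_\rho+O_\zeta(\varepsilon^{5/4}). \tag{4.8}$$

Since $G_\rho$ is radial, we may assume that $\zeta$ is radial. Put

$$\mu=\rho-8\pi\delta_0,\qquad\varphi(y)=\varphi_\zeta(y)=\int\zeta(x)\big(|x|^2-|y|^2\big)_+dx .$$

Then $\int\zeta G_\rho=\int\varphi\,d\mu$. The function $\varphi$ is smooth and compactly supported. It equals $\varphi(0)+\alpha|y|^2$ on some disc $B_{2r}$. So $H_\varphi=2\alpha$ on $B_{2r}\times B_{2r}$, and we use this value at $(0,0)$.

Substitute $\rho=8\pi\delta_0+\mu$ into (3.1). The two terms without $\mu$ are $32\pi\alpha$ and $-32\pi\alpha$, and they cancel. This leaves

$$\frac d{dt}\int\varphi\,d\mu=\int L\varphi\,d\mu-\frac1{4\pi}\iint H_\varphi\,d\mu\,d\mu+O_\zeta(\varepsilon^2),\qquad L=\Delta-\frac{4y}{|y|^2}\cdot\nabla .$$

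Regard radial functions as functions of $\sigma$. Then

$$\varphi''=\pi\zeta,\qquad L\varphi=4\sigma\varphi''-4\varphi',\qquad (L\varphi)''=4\pi(\sigma\zeta')'=\pi\Delta\zeta .$$

Both $L\varphi_\zeta$ and $\varphi_{\Delta\zeta}$ vanish for large $\sigma$, so they are equal. This gives the main term of (4.8).

For the quadratic term, split $\mu=\mu_{\rm in}+\mu_{\rm out}$ at $|y|=r$. By (4.5), $\mu_{\rm in}$ has total signed mass $O_r(\varepsilon)$, and $\int|y|\,d|\mu_{\rm in}|=O_r(\varepsilon^{1/2})$.

- The in–in term is $2\alpha\,\mu_{\rm in}(\mathbb R^2)^2=O_\zeta(\varepsilon^2)$.
- For $|y|\ge r$, the function $H_\varphi(\cdot,y)$ has $C^1(B_r)$ norm at most $C_\zeta/(1+|y|)$. Indeed, it is constant if $|y|\le2r$, and otherwise $|x-y|\ge r$. So the in–out terms are $O_\zeta(\varepsilon^{1/2}\varepsilon^{3/4})$.
- The out–out term is $O_\zeta(\varepsilon^{3/2})$, by (4.5) and (4.6).

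This proves (4.8).

**Step 4: the origin is removable.** Put $V=G_\rho/\varepsilon-U$. We claim that for every compact $Q\subset\mathbb R^2\setminus\{0\}$,

$$\sup_{Q\times[0,t_1]}|V|\to0\quad\text{as }\varepsilon\to0,\text{ uniformly in }f,\rho,b,t_1. \tag{4.9}$$

We have $V(\cdot,0)=0$ and $|V|\le C(1+|x|^3)$. By (4.5), $G_\rho/\varepsilon$ is locally Lipschitz in $x\ne0$, with uniform constants. The heat kernel gives the same for $U$. By (4.8), each function $t\mapsto\int\zeta V$ is uniformly Lipschitz. So the functions $V$ are equicontinuous in $(x,t)$, locally in $x\ne0$.

Take any sequence with $\varepsilon\to0$, and extend $V$ as a constant in time after $t_1$. Along a subsequence, $t_1\to t_\infty$ and $V\to V_\infty$ locally uniformly in $x\ne0$. The limit has zero initial data and solves the heat equation for $x\ne0$, $0<t<t_\infty$.

The function

$$\Psi=\log(1/|x|)+|x|^4+16|x|^2t+32t^2$$

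is positive and solves the heat equation for $x\neq0$. Also $V_\infty/\Psi\to0$ as $|x|\to0$ and as $|x|\to\infty$. The maximum principle on annuli gives $|V_\infty|\le\beta\Psi$ for every $\beta>0$. Hence $V_\infty=0$, which proves (4.9).

**Step 5: proof of (a).** The lower bound follows from (4.5).

Suppose that a disc $B(y_0,\varepsilon)$ with $|y_0|\le1/2$ has mass greater than $8\pi-\varepsilon^2$. By (4.4), the rest of $B_2$ has mass $O(\varepsilon)$. Then (4.7) gives $|y_0|\le C\varepsilon^{3/4}$. So for $|x|\in\{\lambda/2,1/2\}$,

$$G_\rho(x)\ge\big(|x|^2-C\varepsilon^{3/2}\big)(8\pi-\varepsilon^2)-8\pi|x|^2\ge-C\varepsilon^{3/2}.$$

But (4.3) and (4.9) give $G_\rho\le-\lambda^2\varepsilon/8$ at one of these radii. This is a contradiction for small $\varepsilon$.

**Step 6: proof of (b).** Put

$$\xi=\frac1{8\pi}\int x\chi\,\rho(t')=O(\varepsilon^{3/4}),\qquad \tilde f=\lambda^2\rho(\xi+\lambda\,\cdot\,,t').$$

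Moving the centre to $\xi$ changes the integrand of $G_\rho$ by at most $2|\xi||y|+|\xi|^2$. By (4.5), it changes $G_\rho$ by $O(\varepsilon^{5/4})$ on $B_1$. Hence, by (4.9),

$$\frac{G_{\tilde f}(x)}{\varepsilon'}=\frac{U(\lambda x,t')}{E\lambda^2}+o(1)\qquad(\varepsilon\to0),$$

locally uniformly in $0<|x|\le1/\lambda$.

Let $\ell_0=4C_1$ and $\sigma_0=\max(1/\eta,\ell_0^2+1)$. Fix $\lambda\le2^{-20}$ so small that (4.3) holds, $\lambda^2\sigma_0\le1$, $C_1\lambda\le1/2$, and the error in (4.2) is at most $\eta/2$ for $|x|^2\le\sigma_0$. For small $\varepsilon$, the inequality in (G1) then holds for $(\tilde f,\varepsilon')$ on the whole range $\eta\le|x|^2\le\sigma_0$.

We next check (G2). For $1\le\ell\le\ell_0$, convexity on $[\ell^2,\ell^2+1]$ gives $\tilde f(B_\ell)-8\pi\le(1+2\eta)\varepsilon'$. For $\ell\ge\ell_0$, (4.4) gives

$$\tilde f(B_\ell)-8\pi\le C_1\varepsilon(2+\lambda\ell)\le\varepsilon\ell\le2\varepsilon'\ell .$$

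Finally, $\chi(y)$ and $\chi((y-\xi)/\lambda)$ both equal $1$ on $B_{\lambda/2}$ and vanish outside $B_2$. By (4.5),

$$\int x\chi\tilde f=\lambda^{-1}\Big(\int y\chi\,\rho(t')-8\pi\xi\Big)+O_\lambda(\varepsilon)=O_\lambda(\varepsilon).$$

This gives (G3) for small $\varepsilon$. $\square$

## 5. Proof of Theorem 1

**The data.** Decrease $\varepsilon_*$ so that $\varepsilon_*+\sqrt{\varepsilon_*}\le m_0$. Fix

$$0<\varepsilon_0<\min(\varepsilon_*/4,\ M_0-8\pi,\ \delta/2,\ \eta).$$

Choose a radial $0\le f\in C_c^\infty(B_{\sqrt\eta})$ with mass $8\pi+\varepsilon_0$ and second moment $\varepsilon_0$. Choose $0\le\rho_1\in C_c^\infty(\Omega\setminus\{x_*\})$ with mass $M_0-8\pi-\varepsilon_0$. Set

$$\rho_0=R_0^{-2}f\big((x-x_*)/R_0\big)+\rho_1,\qquad R_n=\lambda^nR_0 .$$

The radius $R_0$ is chosen last. Every smallness condition on it below is independent of $n$.

For small $R_0$, the function $R_0^2\rho_0(x_*+R_0\,\cdot\,)$ is $\varepsilon_0$-good. Next apply (2.4) with $k_0=\|\rho_1\|_\infty+1$. For $t\le R_0^2$ and every set $E$ with $|E|\le2\pi R_0^2$,

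$$\rho(t)(E)\le\frac{8\pi+\varepsilon_0+k_0|E|}{1-k_0t}\le8\pi+2\varepsilon_0. \tag{5.1}$$

We use only these two facts, the mass bound $M$, and $\|\rho_0\|_\infty\le CR_0^{-2}$. All four persist under small perturbations in $L^1\cap L^\infty$, which gives the stability assertion.

**The induction.** Start from $t_0=0$ and $X_0=x_*$. We construct $t_n<T_*$, $X_n$ and $\varepsilon_n$ with

$$0<t_{n+1}-t_n\le R_n^2/2,\qquad|X_{n+1}-X_n|\le R_n,$$

and with the following properties.

1. $R_n^2\rho(X_n+R_n\,\cdot\,,t_n)$ is $\varepsilon_n$-good, and $\varepsilon_n\ge R_n^{1/20}$.
2. For $0\le t<t_n$, every disc of radius $R_n^2$ has mass at most $8\pi-R_n^{1/10}$.
3. $Y\le\exp(R_n^{-1/4})$ on $[0,t_n]$.

These hold for $n=0$. Assume them for some $n$, and write $R=R_n$.

By (4.1) and (5.1), $\varepsilon_n\le4\varepsilon_0\le\varepsilon_*$. Take $t'$ and $\varepsilon'$ from Proposition 4.1, and put $t_{n+1}=t_n+R^2t'$. Note that $t_{n+1}\le R_0^2<T_0$.

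Let $\bar t$ be the supremum of the times $t\le t_{n+1}$ such that the solution exists on $[0,t]$ with $Y\le\exp(2R^{-1/4})$. By the continuation criterion, $\bar t<T_*$. Lemma 3.1 gives

$$|b|\le CR^{-1/4}\quad\text{on }B_*\times[0,\bar t\,]. \tag{5.2}$$

The rescaled drift is therefore at most $CR^{3/4}\le\varepsilon_n^2$. Also $B(X_n,4R/\varepsilon_n)\subset B_*$. So Proposition 4.1 applies on $[t_n,\bar t\,]$.

During this interval, discs of radius $R^2\le\varepsilon_nR$ are of two kinds.

- A disc centred in $B(X_n,R/2)$ has mass at most $8\pi-\varepsilon_n^2\le8\pi-R^{1/10}$.
- Any other disc is disjoint from $B(X_n,R/4)$, which has mass at least $8\pi-\sqrt{\varepsilon_*}$. By (5.1), it has mass at most $2\varepsilon_0+\sqrt{\varepsilon_*}\le m_0$.

Thus the bound in property 2 holds on all of $[0,\bar t\,]$.

Let $t\in[t_n,\bar t\,]$ with $t\ge R^8$. Apply Lemma 3.3 to the discs of the first kind, with

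$$r=R^2,\qquad a=R^{1/10},\qquad s_*=\exp(-R^{-1/5}).$$

The right-hand side of that lemma tends to zero with $R$. So at time $t$ every disc of radius $\sqrt{s_*}$ has mass at most $m_0$. By Lemma 3.2, $Y'(t)\le0$ whenever $Y(t)\ge2M\exp(R^{-1/5})$.

For $t\le R^8$, (2.5) gives $Y\le CR_0^{-2}$. Together with property 3, these bounds show that $Y\le\exp(R^{-1/4})$ on $[0,\bar t\,]$. This strictly improves the bound defining $\bar t$, so $\bar t=t_{n+1}$.

Now apply Proposition 4.1(b), and set $X_{n+1}=X_n+R\xi$ and $\varepsilon_{n+1}=\varepsilon'$. Since $\lambda\le2^{-20}$,

$$\varepsilon_{n+1}\ge\varepsilon_n/2\ge R_{n+1}^{1/20}.$$

The bounds in properties 2 and 3 only weaken when $R_n$ is replaced by $R_{n+1}$. This closes the induction.

**Conclusion.** The times $t_n$ increase to a limit at most $R_0^2$. The points $X_n$ converge to some $X$ with $|X-x_*|\le2R_0$. By (4.1),

$$\rho(t_n)\big(B(X_n,R_n)\big)\ge8\pi,\qquad R_n\to0. \tag{5.3}$$

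Hence $T_*=\lim t_n\le R_0^2$.

By (5.2), $\int_0^{T_*}\|b\|_{L^\infty(B_*)}\,dt\le C\sum_n R_n^{7/4}<\infty$. So (3.1) shows that $\rho(t)$ has a weak limit in $B_*$ as $t\uparrow T_*$. Its mass at $X$ is at least $8\pi$ by (5.3), and at most $8\pi+2\varepsilon_0$ by (5.1). $\square$

*Remark.* The fluid equation entered only through Lemma 3.1. The proof therefore also applies to any force $\rho\nabla\Phi$ with $\Phi$ smooth and $\nabla\Phi$ bounded.

## 6. Proof of Theorem 2

Constants now depend only on $\Omega$ and $\nu$. Translate $\Omega$ so that $x_d\ge0$ in it. Put $\tau=1/(4A)$ and $m(t)=\int\rho(t)$. Consider any weak solution. By (2.5) and (2.3),

$$\rho\le2A\ \text{ on }[0,2\tau],\qquad\int_0^\tau\|\nabla\rho\|_2^2\le CA^2. \tag{6.1}$$

**Step 1: energy.** Test the density equation with $\min(\rho/\beta,1)$ and with $x_d\min(\rho/\beta,1)$, and let $\beta\to0$. The terms with the factor $\beta^{-1}|\nabla\rho|^2$ have a good sign. The terms with the factor $\beta^{-1}\rho\,\nabla\rho\cdot\nabla c$ are supported in $\{0<\rho<\beta\}$ and tend to zero. We find that $m$ is nonincreasing, and that

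$$\int x_d\rho(t)\le\int x_d\rho_0+\int_0^t\!\!\int\rho\,(u_d+\partial_dc).$$

Combine this with (2.1) and $|\int\rho\,\partial_dc|\le CY$. The result is

$$\sup_{t\le\tau}\|u(t)\|_2^2+\int_0^\tau\|\nabla u\|_2^2\le CgA. \tag{6.2}$$

**Step 2: a test field.** Let $D(x)=\operatorname{dist}(x,\partial\Omega)$ and $h=g^{-1/7}$. Take a smooth $\Theta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define

$$\theta=\Theta\Big(\frac{\log D}{\log h}\Big),\qquad w=\partial_1(x_1\theta)\,e_d-\partial_d(x_1\theta)\,e_1 .$$

For large $g$, the field $w$ is smooth and divergence free. It equals $e_d$ where $D\ge h$ and vanishes where $D\le h^2$. Direct differentiation gives

$$|\nabla w|\le\frac C{D^2\log g},\qquad\|w\|_2\le Ch^{-1},\qquad\|\nabla w\|_2\le Ch^{-3}.$$

By Hardy's inequality,

$$\Big|\int u\otimes u:\nabla w\Big|\le\frac C{\log g}\|\nabla u\|_2^2. \tag{6.3}$$

Since $\rho\in H_0^1$, we have $m=-\int x_1\partial_1\rho$. Also $\int\rho w_d=-\int x_1\theta\,\partial_1\rho$. Therefore

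$$\Big|m-\int\rho w_d\Big|\le Ch^{1/2}\|\nabla\rho\|_2. \tag{6.4}$$

**Step 3: loss of mass.** Test the momentum equation with $w$:

$$g\int_0^\tau\!\!\int\rho w_d=\int(u_0-u(\tau))\cdot w+\int_0^\tau\!\!\int(\kappa\,u\otimes u-\nu\nabla u):\nabla w .$$

By (6.1)–(6.4),

$$\tau m(\tau)\le\int_0^\tau m\le C\Big(h^{1/2}A^{1/2}+h^{-1}\sqrt{A/g}+\frac A{\log g}+h^{-3}g^{-1/2}\Big)\le\frac{CA}{\log g}.$$

Thus $m(t)\le CA^2/\log g$ for all $t\ge\tau$.

**Step 4: boundedness and decay.** Suppose that $\rho\le B$ on $[s,t]$. By (2.2), the function $v=e^{-Bt}\rho$ satisfies

$$\frac d{dt}\int v^p+2\|\nabla v^{p/2}\|_2^2\le0\qquad(p\ge2),$$

and its mass does not increase. Nash's iteration [FS] then gives

$$\|\rho(t)\|_\infty\le C(t-s)^{-d/2}e^{B(t-s)}m(s). \tag{6.5}$$

Take $B=2A$ and $s=t-\tau$. For $t\ge2\tau$, as long as $\rho\le2A$ on $[0,t]$, we get

$$\|\rho(t)\|_\infty\le\frac{CA^{2+d/2}}{\log g}\le\min(1,\gamma). \tag{6.6}$$

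The last inequality is the hypothesis on $g$. By (2.5), the bound $\rho\le2A$ then lasts until $t+2\tau$. By induction, (6.6) holds for all $t\ge2\tau$.

Now (2.3) gives $Y'\le-\gamma Y$ for $t\ge2\tau$. Applying (6.5) with $B=1$ and $t-s=1$ gives the stated decay.

**Step 5: existence.** Use Leray's regularization. Replace $u\cdot\nabla u$ by $(J_nu)\cdot\nabla u$ and $u_0$ by $J_nu_0$, where $J_n=(1+\mathcal A/n)^{-1}$. This system has a local strong solution, which continues while $\rho$ is bounded.

Since $\|\nabla J_nu\|_2\le\|\nabla u\|_2$, estimate (6.3) holds for $J_nu\otimes u$. So Steps 1–4 apply uniformly in $n$, and the approximate solutions are global. The Aubin–Lions lemma gives a weak solution in the limit. If $d=2$ or $\kappa=0$, a bounded density gives smoothness for $t>0$ by the standard parabolic bootstrap. $\square$

## 7. Proof of Theorem 3

Constants now depend on $\Omega$ and $A$, and on other quantities only when shown. Translate $\Omega$ so that $x_2\ge0$. By (2.3) and $\|\rho\|_3^3\le C\|\rho\|_{H^1}Y$,

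$$Y'+\|\nabla\rho\|_2^2\le C(1+Y^2). \tag{7.1}$$

Fix $\Lambda>1+A^2|\Omega|$, to be chosen large. It suffices to show that $Y<2\Lambda$ at all times when $S$ is large.

Suppose not. Then there is a sequence of solutions, with $\nu\to\infty$ and $g/\nu\to\infty$, for which $Y$ first reaches $2\Lambda$ at some time $t_*$. By (7.1), there is an interval $I=[t_*-c/\Lambda,t_*]\subset[0,\infty)$ such that

$$\Lambda\le Y\le2\Lambda\ \text{ on }I,\qquad\frac1{|I|}\int_I\|\nabla\rho\|_2^2\le C\Lambda^2. \tag{7.2}$$

**Energy.** The energy $\mathcal E=\|u\|_2^2/(2g)+\int x_2\rho$ satisfies

$$\mathcal E'+\frac\nu g\|\nabla u\|_2^2=\int(\rho\,\partial_2c-\partial_2\rho)\le C_\Lambda+\|\nabla\rho\|_2^2\quad\text{on }[0,t_*].$$

Adding (7.1) gives $(\mathcal E+Y)'+\frac\nu g\|\nabla u\|_2^2\le C_\Lambda$. By Poincaré's inequality and $\nu\ge1$,

$$\sup_I\|u\|_2^2\le C_\Lambda g,\qquad\int_I\|u\|_{H^1}^2\le C_\Lambda g/\nu .$$

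**Stratification.** Let $w\in C_c^\infty(\Omega)$ be divergence free, and put $a(t)=\int\rho w_2$. Then $|a|\le C_w$ and $|a'|\le C_{w,\Lambda}(1+\|u\|_2)$. Testing the momentum equation with $a(t)w$ gives

$$g\int_Ia^2\le C_{w,\Lambda}\Big(\sup_I\|u\|_2+\int_I\|u\|_2^2+\nu\int_I\|\nabla u\|_2\Big)\le C_{w,\Lambda}\Big(\sqrt g+\frac g\nu+\sqrt{\nu g}\Big).$$

So $\int_Ia^2\to0$ along the sequence.

Apply this to a countable family of such $w$ that is dense in $L^2_\sigma$. By (7.2), we can choose times in $I$ at which $\|\nabla\rho\|_2\le C\Lambda$ and along which every $a$ in the family tends to zero. Rellich's theorem gives a limit $q\ge0$ of the densities at these times, with

$$\|q\|_1\le C,\qquad\|q\|_2^2\ge\Lambda,\qquad\|\nabla q\|_2\le C\Lambda .$$

Moreover $\int qw_2=0$ for all divergence-free test fields $w$. This means that $\partial_1q=0$.

**Contradiction.** Every point of $\Omega$ lies in a disc of fixed radius $r_\Omega$ contained in $\Omega$. In that disc, $q$ depends only on $x_2$. Let $\omega(x_2)$ be the width of the disc. On any interval of its heights of length $\ell\le r_\Omega$,

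$$\int\omega\ge c\ell^{3/2},\qquad\int\omega^{-1}\le C\ell^{1/2}.$$

The first bound controls the minimum of $q$ on the interval, and the second controls its oscillation. Hence

$$\|q\|_\infty\le C\ell^{-3/2}\|q\|_1+C\ell^{1/4}\|\nabla q\|_2 .$$

This is the scaling of dimension $3/2$ found in [KS]. Taking $\ell=\Lambda^{-4/7}$ gives

$$\Lambda\le\|q\|_1\|q\|_\infty\le C\Lambda^{6/7},$$

which is false for large $\Lambda$. So $Y<2\Lambda$ at all times, and the solution is global. $\square$
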